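\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{definition}[thm]{Definition}
\newtheorem{q}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tN}{\widetilde{\mathcal{N}}}
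\newcommand{\tg}{\widetilde{\mathfrak{g}}}
\newcommand{\pol}{\mathrm{pol}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\grDR}{\mathrm{gr}^F_{-p}\mathrm{DR}}

\title[Commuting varieties and the Delta Conjecture]{Commuting varieties and a skewing formula \\ for the Delta Conjecture in all $t$-degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the variety of pairs of commuting nilpotent $k\times k$ matrices is Cohen--Macaulay, and we determine the bigraded $GL_k$-character of its coordinate ring. It follows that the full symmetric function $\omega\Delta'_{e_{k-1}}e_n$ of the Delta Conjecture is obtained from this ring by a skewing operator, and that its Schur coefficients are the Hilbert series of spaces of covariants. Setting $t=0$ recovers the skewing formula of Gillespie and Griffin.

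Along the way we prove that the commuting scheme of every complex reductive Lie algebra is reduced, normal and Cohen--Macaulay. The proofs use differential forms on the Springer and Grothendieck--Springer resolutions.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Many Schur positive symmetric functions are characters of rings that come from geometry. The Hall--Littlewood polynomials arise in this way twice. They describe the cohomology rings of Springer fibers, and for rectangular shapes they describe the coordinate ring of the \emph{nilpotent cone} $\cN\subset\mathfrak{gl}_k$. Kostant \cite{Kostant} proved that $\cN$ is a complete intersection, hence Cohen--Macaulay, and Hesselink \cite{Hesselink} computed its graded character:
\begin{equation}\label{eq:Hesselink}
\mathrm{ch}_q\,\bC[\cN]=\sigma\Bigg(\prod_{i<j}\frac1{1-q\,x_i/x_j}\Bigg).
\end{equation}
Here $\sigma$ is Weyl symmetrization in $x_1,\dots,x_k$. Multiplying \eqref{eq:Hesselink} by $(x_1\cdots x_k)^a$ and keeping the polynomial characters gives the transformed Hall--Littlewood polynomial $H_{(a^k)}(x;q)$.

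The \emph{Delta Conjecture} of Haglund, Remmel and Wilson \cite{HRW} concerns a symmetric function $\Delta'_{e_{k-1}}e_n$ with two parameters $q,t$. Its rise version was proved in \cite{DM,BHMPS}, and a proof of its valley version appears in \cite{Theta}. These results give monomial expansions. At $t=0$, Gillespie and Griffin \cite{GG} obtained a Schur expansion from the skewing formula
\begin{equation}\label{eq:GG}
\omega\Delta'_{e_{k-1}}e_n\big|_{t=0}=s_{((n-k)^{k-1})}^\perp H_{((n-k+1)^k)}(x;q),
\end{equation}
which they proved using the partial resolutions of Borho and MacPherson \cite{BM}. They conjectured formulas of the same kind for the coefficients of $t$ and $t^2$, and asked for a version valid in all $t$-degrees \cite[Question 8.3]{GG}.

Gillespie, Gorsky and Griffin \cite{GGG1} found such an identity of symmetric functions, in which $H_{((n-k+1)^k)}$ is replaced by a function from the Rational Shuffle Theorem. They later interpreted it in the homology of affine Springer fibers \cite{GGG2}. In this paper we find the ring that plays the role of $\bC[\cN]$ when both parameters are present, and we prove the two-parameter forms of the theorems of Kostant and Hesselink for it.

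\subsection{The nilpotent commuting variety}

Let $V=\bC^k$. The \textbf{nilpotent commuting variety} is
\[
\cC_k=\{(X,Y)\in\cN\times\cN\mid XY=YX\},
\]
with its reduced structure. The group $GL(V)$ acts on it by conjugation. Its coordinate ring is bigraded, with $q$ and $t$ recording the degrees in $X$ and $Y$.

\begin{thm}\label{thm:main}
For every $k$, the variety $\cC_k$ is Cohen--Macaulay. The bigraded character of $\bC[\cC_k]$ is
\begin{equation}\label{eq:D}
\cD_k(x;q,t):=\sigma\Bigg(\frac{\prod_{i+1<j}(1-qt\,x_i/x_j)}{\prod_{i<j}(1-q\,x_i/x_j)(1-t\,x_i/x_j)}\Bigg).
\end{equation}
\end{thm}

\begin{definition}
Let $H_{(a^k)}(x;q,t)$ be the symmetric function obtained from the character of $(\det V)^{\otimes a}\otimes\bC[\cC_k]$ by keeping only the polynomial representations.
\end{definition}

The part of $\bC[\cC_k]$ of degree zero in $Y$ is $\bC[\cN]$, so $H_{(a^k)}(x;q,0)=H_{(a^k)}(x;q)$. Combining Theorem \ref{thm:main} with an identity of Blasiak, Haiman, Morse, Pun and Seelinger \cite{BHMPS}, we obtain the following extension of \eqref{eq:GG}.

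\begin{thm}\label{thm:Delta}
For $1\le k\le n$ we have
\[
\omega\Delta'_{e_{k-1}}e_n=s_{((n-k)^{k-1})}^\perp H_{((n-k+1)^k)}(x;q,t).
\]
This is the bigraded Frobenius character of the $S_n$-module
\[
\Hom_{GL(V)}\big(V^{\otimes n},\ \det V\otimes\Sym^{n-k}V\otimes\bC[\cC_k]\big).
\]
\end{thm}

Theorem \ref{thm:main} also has a geometric consequence. Its case $r=1$ is Haiman's theorem on the punctual Hilbert scheme \cite{Haiman}.

\begin{corollary}\label{cor:Quot}
For all $r$ and $k$, the punctual Quot scheme of length $k$ quotients of $\bC[[x,y]]^r$, with its reduced structure, is Cohen--Macaulay.
\end{corollary}

Baranovsky \cite{Baranovsky} proved that $\cC_k$ is irreducible. To our knowledge, the Cohen--Macaulay property was known only for $k\le3$ \cite{Ngo} and, by Haiman's theorem, at pairs for which $V$ or $V^*$ has a cyclic vector. The series \eqref{eq:D} is familiar as the Euler characteristic of a dg scheme of commuting strictly triangular matrices, which appears in work of Gorsky and Negu\c{t} \cite{GN}. Ma \cite{Ma} used Hodge modules to study related complexes on $\cC_k$ attached to cuspidal local systems. The content of Theorem \ref{thm:main} is that the Euler characteristic \eqref{eq:D} involves no cancellation between cohomology groups, and that the one surviving group is the coordinate ring.

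\subsection{The commuting scheme}

One step in the proof works in every Lie type. Let $G$ be a connected complex reductive group with Lie algebra $\fg$. The \textbf{commuting scheme} $\fC\subset\fg\times\fg$ is the subscheme defined by the equations $[X,Y]=0$.

\begin{thm}\label{thm:comm}
The scheme $\fC$ is reduced, normal and Cohen--Macaulay.
\end{thm}

For $\mathfrak{gl}_k$ this is the conjecture usually attributed to Artin and Hochster, which was checked by computer for $k\le4$ \cite{Hreinsdottir}. Ginzburg \cite{Ginzburg} proved that the normalization of $\fC_{\mathrm{red}}$ is Cohen--Macaulay. The invariant ring $\bC[\fC]^G$ is reduced by \cite{GanGinzburg,LNY}. Reducedness and normality are also claimed, by other methods, in a preprint of Charbonnel \cite{Charbonnel}.

Our proof shows that $\bC[\fC]$ is a direct summand of Ginzburg's Cohen--Macaulay module, by means of the classical trace map on differential forms. This argument is short and may have been noticed independently. Theorem \ref{thm:main} requires in addition a vanishing theorem for logarithmic forms, Theorem \ref{thm:log}.

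\subsection{Outline}

Section \ref{sec:background} collects the results that we use. In Section \ref{sec:vanishing} we prove the vanishing theorems. We prove Theorem \ref{thm:comm} in Section \ref{sec:comm} and Theorem \ref{thm:main} in Section \ref{sec:main}. In Section \ref{sec:Delta} we deduce Theorem \ref{thm:Delta} and confirm the conjecture of Gillespie and Griffin on the coefficient of $t$. Section \ref{sec:next} lists questions that we leave open.

\section{Background}\label{sec:background}

All varieties are over $\bC$. We write $\bP(E)$ for the space of lines in $E$.

\subsection{Characters and symmetric functions}

For a series $f$ in $q,t$ whose coefficients are Laurent polynomials in $x_1,\dots,x_k$, set
\[
\sigma(f)=\sum_{w\in S_k}w\Bigg(\frac{f}{\prod_{i<j}(1-x_j/x_i)}\Bigg).
\]
If $\nu\in\mathbb{Z}^k$ is weakly decreasing, then $\sigma(x^\nu)$ is the character of the irreducible $GL(V)$-module $V_\nu$. The linear map $\pol$ sends this character to the Schur function $s_\nu$ if $\nu_k\ge0$, and to $0$ otherwise. As usual, $s_\nu^\perp$ is the adjoint of multiplication by $s_\nu$.

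The only fact that we need about the Delta operator is the following. It is the case $l=0$ of \cite[Theorem 4.4.1]{BHMPS}, together with the bound on the number of rows that accompanies that theorem.

\begin{thm}[\cite{BHMPS}]\label{thm:BHMPS}
For $1\le k\le n$,
\[
\omega\Delta'_{e_{k-1}}e_n=\pol\big(x_1\cdots x_k\,h_{n-k}(x_1,\dots,x_k)\,\cD_k(x;q,t)\big).
\]
\end{thm}

\subsection{Commuting varieties and Springer resolutions}\label{sub:Springer}

Let $r$ be the rank of $\fg$, let $\ft$ be a Cartan subalgebra, and let $W$ be the Weyl group. We use the following facts.
\begin{itemize}
\item $\fC$ is irreducible of dimension $\dim\fg+r$, and the pairs with $X$ regular semisimple are dense in it \cite{Richardson}.
\item Outside a subset of codimension at least $2$ in $\fC$, the common centralizer of $X$ and $Y$ has dimension $r$ \cite{Popov}. At such a point the tangent space of the scheme $\fC$ has dimension $\dim\fg+r$, so $\fC$ is smooth there.
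\item $\cC_k$ is irreducible of dimension $k^2-1$ \cite{Baranovsky}.
\end{itemize}

Let $\tg$ be the variety of pairs $(\fb,X)$, where $\fb$ is a Borel subalgebra containing $X$. The projection $\pi:\tg\to\fg$ is projective, and it is \'etale of degree $|W|$ over the regular semisimple locus. There is a smooth $G$-invariant map $\tg\to\ft$ whose zero fiber is the Springer resolution $\tN=T^*(G/B)$.

For any parabolic subgroup $P$, the variety $M=T^*(G/P)$ is projective over $\fg$ and satisfies
\begin{equation}\label{eq:symplectic}
\dim(M\times_\fg M)=\dim M,\qquad \Omega^p_M\cong\Omega_M^{\dim M-p}.
\end{equation}
The isomorphism comes from the symplectic form. For $GL(V)$, the points of $M$ are the pairs $(X,E_\bullet)$ with
\[
0=E_0\subsetneq E_1\subsetneq\cdots\subsetneq E_s=V,\qquad XE_i\subseteq E_{i-1}.
\]
If the numbers $\dim E_i/E_{i-1}$ are the column lengths of a partition $\lambda$, in any order, then $M$ is a resolution of the closure of the nilpotent orbit of Jordan type $\lambda$.

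\subsection{Koszul complexes}

Put $S=\bC[\fg\times\fg]$. Let $Z$ be a smooth connected variety that is proper over $\fg\times\fg$. Let $K$ be the Koszul complex of a section of a vector bundle $\cW$ on $Z$, with $\bigwedge^p\cW^*$ in degree $-p$. Set
\[
K'=K\otimes\det\cW\otimes\omega_Z,\qquad d=\dim Z-\operatorname{rank}\cW,\qquad c=2\dim\fg-d.
\]
Grothendieck duality gives
\begin{equation}\label{eq:duality}
R\Hom_S(R\Gamma(K),S)[c]\cong R\Gamma(K').
\end{equation}

\begin{lemma}\label{lem:CM}
Suppose that the zero locus of the section has image of dimension at most $d$ in $\fg\times\fg$, and that $R\Gamma(K)$ and $R\Gamma(K')$ have no cohomology in positive degrees. Then $R\Gamma(K)$ is concentrated in degree $0$, where it is zero or a Cohen--Macaulay module of dimension $d$.
\end{lemma}

\begin{proof}
If a finitely generated $S$-module $E$ has support of codimension at least $c$, then $\mathrm{Ext}^i_S(E,S)=0$ for $i<c$. So on complexes with such support, the duality $R\Hom_S(-,S)[c]$ takes those with cohomology in degrees $\le0$ to those with cohomology in degrees $\ge0$. By \eqref{eq:duality}, both of our complexes are concentrated in degree $0$. Hence $E=H^0R\Gamma(K)$ satisfies $\mathrm{Ext}_S^i(E,S)=0$ for $i\ne c$.
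\end{proof}

Let $M$ be a smooth $G$-variety. Each $Y\in\fg$ defines a vector field on $M$, and these form a section of the pullback of $T_M$ to $M\times\fg$. We denote its Koszul complex by
\[
K(M)=\big(\cdots\to\Omega^2_M\boxtimes\cO_\fg\to\Omega^1_M\boxtimes\cO_\fg\to\cO_{M\times\fg}\big).
\]
The differential is contraction with the vector field. In particular, $K(\fg)$ is the Koszul complex of the equations $[X,Y]=0$.

The vector fields on $\tg$ are tangent to the fibers over $\ft$, so the relative forms $\Omega^p_{\tg/\ft}$ give a Koszul complex $K(\tg/\ft)$. Likewise, if $D\subset M$ is a $G$-stable simple normal crossings divisor, the forms $\Omega^p_M(\log D)$ give a Koszul complex $K(M,D)$.

\subsection{Hodge modules}

We use three results of Saito \cite{Saito1,Saito2}. Let $f:M\to Z$ be projective, with $M$ smooth and $Z$ quasiprojective.
\begin{enumerate}
\item[(S1)] The direct image $f_*\bQ^H_M$ is a direct sum of shifts of intersection complexes of polarizable variations of Hodge structure.
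\item[(S2)] The functor $\grDR$ takes $f_*\bQ^H_M$ to $Rf_*\Omega^p_M[-p]$.
\item[(S3)] If $\mathcal{M}$ is a polarizable Hodge module on a projective variety and $\cA$ is ample, then $\grDR(\mathcal{M})\otimes\cA$ has no hypercohomology in positive degrees \cite[Proposition 2.33]{Saito2}.
\end{enumerate}
The next lemma is a standard consequence.

\begin{lemma}\label{lem:Nakano}
Let $M$ be smooth and connected, and let $\cA$ be an ample line bundle on a smooth projective variety $Q$, possibly a point. Let $f:M\to Z=\fg\times Q$ be projective with $\dim(M\times_ZM)\le\dim M$. Then $H^j(M,\Omega^p_M\otimes f^*\cA)=0$ for $p+j>\dim M$.
\end{lemma}

\begin{proof}
The map $f$ is semismall, so $f_*\bQ^H_M[\dim M]$ is a single Hodge module. Extend it to a Hodge module $\mathcal M$ on $\bP\times Q$, where $\bP=\bP(\fg\oplus\bC)$. Apply (S3) with $\cO(l)\boxtimes\cA$ for $l\gg0$. By Serre's theorems, the direct image of $\grDR(\mathcal M)\otimes\cA$ on $\bP$ has no cohomology sheaves in positive degrees. By (S2), its sections over the affine open set $\fg$ are $R\Gamma(M,\Omega^p_M\otimes f^*\cA)[\dim M-p]$.
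\end{proof}

\section{Vanishing theorems for differential forms}\label{sec:vanishing}

\begin{definition}
For a vector bundle $\cE$ on a smooth variety $M$, set
\[
\delta(M,\cE)=\max\{\,j-p\mid H^j(M,\Omega^p_M\otimes\cE)\ne0\,\},
\]
with $\max\emptyset=-\infty$.
\end{definition}

The hypercohomology spectral sequence shows that $R\Gamma(K(M)\otimes\cE)$ has no cohomology in degrees above $\delta(M,\cE)$. Lemma \ref{lem:Nakano} and \eqref{eq:symplectic} give
\begin{equation}\label{eq:Broer}
\delta(T^*(G/P),\cO)\le0.
\end{equation}
This bound is known; compare \cite{Broer,Kaledin}. It is all that Section \ref{sec:comm} requires.

For the rest of this section let $G=GL(V)$ and $k\ge2$. We write points of $\tN$ as pairs $(X,F_\bullet)$ with $F_\bullet$ a complete flag. Put $I=\{1,\dots,k-1\}$ and
\[
D_i=\{(X,F_\bullet)\in\tN\mid XF_{i+1}\subseteq F_{i-1}\},\qquad D=\bigcup_{i\in I}D_i,\qquad D_J=\bigcap_{i\in J}D_i\quad(J\subseteq I).
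\]
Each $D_J$ is a vector bundle over the flag variety, and $D$ has simple normal crossings. The complement of $D$ maps isomorphically onto the regular nilpotent orbit. Since $D_i$ is the zero scheme of a section of $\Hom(F_{i+1}/F_i,F_i/F_{i-1})$, we have
\[
\cA:=\cO(-D)\cong F_1^*\otimes V/F_{k-1}.
\]
Our goal is the following theorem.

\begin{thm}\label{thm:log}
For $j>p$ we have
\[
H^j(\tN,\Omega^p(\log D))=0\qquad\text{and}\qquad H^j(\tN,\Omega^p(\log D)(-D))=0.
\]
\end{thm}

We first bound $\delta$ on certain projective bundles over $T^*(G/P)$, by the method of Le Potier \cite{LePotier}. We then transfer the bound to the varieties $D_J$.

\begin{lemma}\label{lem:model}
Let $M=T^*(G/P)$ be as in Section \ref{sub:Springer}, and put $b=\dim E_1+\dim V/E_{s-1}-2$. Let $M'\to M$ be the bundle of pairs consisting of a line $\ell\subseteq E_1$ and a hyperplane $H\supseteq E_{s-1}$. Then for $a\ge1$,
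\[
\delta\big(M',(\ell^*\otimes V/H)^{\otimes a}\big)\le ab.
\]
\end{lemma}

\begin{proof}
Set $\cE=E_1^*\otimes V/E_{s-1}$. Let $M''$ be the fiber product of $a$ copies of $M'$ over $M$, so that $\dim M''=\dim M+ab$. It maps to $Z=\fg\times(\bP(V)\times\bP(V^*))^a$. The fibers of $M''\times_ZM''\to M\times_\fg M$ have dimension at most $ab$. By \eqref{eq:symplectic}, Lemma \ref{lem:Nakano} therefore applies to $M''$ and $\cO(1,\dots,1)$.

On a projective space, $\Omega^i(1)$ has no cohomology at all when $i>0$. Filtering $\Omega^p_{M''}$ by the number of factors pulled back from $M$, we find that the derived direct image of $\Omega^p_{M''}(1,\dots,1)$ on $M$ is $\Omega^p_M\otimes\cE^{\otimes a}$. So $H^j(M,\Omega^p_M\otimes\cE^{\otimes a})=0$ for $p+j>\dim M+ab$. Replacing $p$ by $\dim M-p$ and using \eqref{eq:symplectic}, we get
\begin{equation}\label{eq:LePotier}
\delta(M,\cE^{\otimes a})\le ab.
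\end{equation}

Now filter $\Omega^p_{M'}(a,a)$ with quotients $\Omega^{p-i}_M\otimes\Omega^i_{M'/M}(a,a)$ for $i\ge0$. By Bott's formula, $\Omega^i(a)$ on $\bP(E)$ has no higher cohomology, and its space of sections is either zero or the Schur functor of shape $(a-i,1^i)$ applied to $E^*$. So the derived direct image of $\Omega^i_{M'/M}(a,a)$ is a sum of direct summands of $\cE^{\otimes a}$. The lemma now follows from \eqref{eq:LePotier}.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $M$ be a vector bundle over a flag variety, and let $f:M\to Z$ be projective, with $Z$ quasiprojective. Suppose that $Z$ is a finite disjoint union of smooth connected locally closed strata, on each of which every $R^if_*\bQ$ is constant. For each stratum $O$, let $g_O:M_O\to Z$ be projective with image $\overline O$, where $M_O$ is smooth and connected. Then for every line bundle $\mathcal{L}$ on $Z$,
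\[
\delta(M,f^*\mathcal{L})\le\max_O\,\delta(M_O,g_O^*\mathcal{L}).
\]
\end{lemma}

\begin{proof}
Write $\mathrm{IC}_O$ for the intersection complex of $\overline O$, normalized to restrict to $\bQ^H$ on $O$. Consider a summand of $f_*\bQ^H_M$ as in (S1). Its cohomology sheaves are direct summands of the sheaves $R^if_*\bQ$, so they are constant on strata. Hence its support is some $\overline O$, and its variation of Hodge structure has trivial monodromy. By the theorem of the fixed part, the summand is $\mathrm{IC}_O\otimes A[-i]$ for a Hodge structure $A$.

Taking cohomology shows that $A$ is a summand of $H^i(M,\bQ)$. Since $M$ has the cohomology of a flag variety, $i=2c$ is even and $A$ is a sum of copies of $\bQ(-c)$. Also, $\mathrm{IC}_O$ is a summand of $g_{O*}\bQ^H_{M_O}$, again by (S1). Thus $f_*\bQ^H_M$ is a summand of a finite sum of objects $g_{O*}\bQ^H_{M_O}(-c)[-2c]$.

By (S2), $Rf_*\Omega^p_M$ is a summand of the corresponding sum of the complexes $Rg_{O*}\Omega^{p-c}_{M_O}[-c]$. So $H^j(M,\Omega^p\otimes f^*\mathcal L)$ embeds in a sum of groups $H^{j-c}(M_O,\Omega^{p-c}\otimes g_O^*\mathcal L)$, and the difference $j-p$ is unchanged.
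\end{proof}

\begin{lemma}\label{lem:orbits}
Let $U\neq0$ be a vector space. The group $GL(U)$ acts with finitely many orbits and connected stabilizers on the pairs $(X,\ell)$, where $X$ is nilpotent and $\ell$ is a line in $\ker X$. Each orbit closure is the image of
\[
\{(X,E_\bullet,\ell)\mid XE_i\subseteq E_{i-1}\text{ for all }i,\ \ell\subseteq E_1\},
\]
where $E_\bullet$ ranges over the partial flags in $U$ of a suitable type.
\end{lemma}

\begin{proof}
Each stabilizer is the unit group of a subalgebra of $\mathrm{End}(U)$, so it is connected. Let $X$ have Jordan type $\lambda$. The subspace $N_i=\ker X\cap\im X^{i-1}$ has dimension $\lambda'_i$, the length of column $i$. Any vector in $N_i\setminus N_{i+1}$ spans the kernel of a block of size $i$ in some Jordan decomposition. So the orbits of the centralizer of $X$ on $\bP(\ker X)$ are the nonempty sets $\bP(N_i)\setminus\bP(N_{i+1})$, and the $N_i$ are the only subspaces of $\ker X$ that it preserves.

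Given such an orbit, order the column lengths of $\lambda$ with $\lambda'_i$ first, and use flags with these step sizes. There is exactly one such flag over $X$. It is preserved by the centralizer, so $E_1=N_i$. The displayed variety is irreducible and its projection is proper, so its image is the closure of the given orbit.
\end{proof}

\begin{prop}\label{prop:strata}
Let $J\subseteq I$.
\begin{enumerate}
\item We have $\delta(D_J,\cO)\le0$.
\item If $J\ne I$ and $a\ge1$, then $\delta(D_J,\cA^a)\le a|J|$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), apply Lemma \ref{lem:transfer} to $D_J\to\cN$, with the nilpotent orbits as strata. Equivariant local systems on them are constant, since stabilizers in $GL(V)$ are connected. Take $M_O$ to be a resolution $T^*(G/P)$ of $\overline O$ and use \eqref{eq:Broer}.

For (2), let $u$ be the smallest and $k-u'$ the largest element of $I\setminus J$. Then $J$ contains the disjoint sets $\{1,\dots,u-1\}$ and $\{k-u'+1,\dots,k-1\}$, so
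\begin{equation}\label{eq:runs}
u+u'-2\le|J|.
\end{equation}
Let $Z$ be the variety of tuples $(X,U,U',\ell,H)$ in which
\begin{itemize}
\item $U\subseteq U'$ are subspaces of $V$ of dimensions $u$ and $k-u'$,
\item $X$ is nilpotent and preserves $U$ and $U'$,
\item $\ell$ is a line in $U\cap\ker X$, and $H$ is a hyperplane containing $U'+\im X$.
\end{itemize}
Define $f:D_J\to Z$ by $f(X,F_\bullet)=(X,F_u,F_{k-u'},F_1,F_{k-1})$. Then $\cA=f^*(\ell^*\otimes V/H)$. Stratify $Z$ by the isomorphism classes of the three blocks
\[
(X|_U,\ \ell),\qquad X|_{U'/U},\qquad (X|_{V/U'},\ H/U').
\]
By Lemma \ref{lem:orbits} and its transpose, there are finitely many strata.

We check that $R^if_*\bQ$ is constant on each stratum. Locally over the variety of flags $U\subseteq U'$, the variety $Z$ is a product of the base, an affine space recording the off-diagonal blocks of $X$, and the space of triples of blocks. Neither $u$ nor $k-u'$ lies in $J$. So each condition $XF_{i+1}\subseteq F_{i-1}$ defining $D_J$ involves only one diagonal block. Hence $f$ is locally the product of an identity map with a map to the space of triples that is equivariant for $GL(U)\times GL(U'/U)\times GL(V/U')$. Stabilizers in this group are connected. So on each stratum, $R^if_*\bQ$ is a local system that is constant when $U$ and $U'$ are fixed. Since the variety of flags $U\subseteq U'$ is simply connected, it is constant on the whole stratum.

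Now fix a stratum $O$. Choose a flag type for the first block by Lemma \ref{lem:orbits}, for the last block by the transposed lemma, and for the middle block by Section \ref{sub:Springer}. Concatenate these types, and let $M_O$ be the corresponding variety $M'$ of Lemma \ref{lem:model}. Taking $U$ and $U'$ to be the appropriate members of $E_\bullet$ defines a projective map $M_O\to Z$. By the same local product description, its image is $\overline O$.

We have $\dim E_1\le u$ and $\dim V/E_{s-1}\le u'$, so $b\le|J|$ by \eqref{eq:runs}. Lemmas \ref{lem:model} and \ref{lem:transfer} complete the proof.
\end{proof}

The case $J=I$ is missing from part (2). We get around it by treating all powers of $\cA$ at once.

\begin{proof}[Proof of Theorem \ref{thm:log}]
We use two standard facts about normal crossings divisors; see \cite{PS}. First, the weight filtration of $\Omega^p(\log D)$ has quotients
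\begin{equation}\label{eq:weight}
\bigoplus_{|J|=i}\Omega^{p-i}_{D_J}\qquad(i\ge0),
\end{equation}
and its bottom term is $\Omega^p$. Second, restriction of forms gives an exact sequence
\begin{equation}\label{eq:Cech}
0\to\Omega^p(\log D)(-D)\to\Omega^p\to\bigoplus_{|J|=1}\Omega^p_{D_J}\to\cdots\to\bigoplus_{|J|=k-2}\Omega^p_{D_J}\to\Omega^p_{D_I}\to0.
\end{equation}
The first assertion follows from \eqref{eq:weight} and Proposition \ref{prop:strata}(1).

For the second, define for $a\ge1$
\[
c_a=\max\{\,j-p\mid H^j(\tN,\Omega^p(\log D)\otimes\cA^a)\ne0\,\},\qquad d_a=\delta(D_I,\cA^a).
\]
We must show that $c_1\le0$. Tensor \eqref{eq:weight} with $\cA^a$. By Proposition \ref{prop:strata}(2), a proper subset $J$ contributes only when $j-p\le a|J|-|J|$. Therefore
\begin{equation}\label{eq:first}
c_a\le\max\big((a-1)(k-2),\ d_a-(k-1)\big).
\end{equation}
Next tensor \eqref{eq:Cech} with $\cA^a$, and read it as a left resolution of $\Omega^p_{D_I}\otimes\cA^a$. Its term in homological degree $k-1$ is $\Omega^p(\log D)\otimes\cA^{a+1}$, and the other terms come from proper subsets $J$. Therefore
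\begin{equation}\label{eq:second}
d_a\le\max\big(a(k-2),\ c_{a+1}-(k-1)\big).
\end{equation}
Put $\gamma_a=c_a-(a-1)(k-2)$. Substituting \eqref{eq:second} into \eqref{eq:first} gives
\[
\gamma_a\le\max(0,\ \gamma_{a+1}-k).
\]
If $\gamma_1>0$, then $\gamma_{a+1}\ge\gamma_a+k$ for every $a$. This is impossible, since $\gamma_a\le c_a\le\dim\tN$. Hence $c_1=\gamma_1\le0$.
\end{proof}

\section{The commuting scheme}\label{sec:comm}

In this section $G$ is any connected reductive group. The following proposition is essentially due to Ginzburg \cite{Ginzburg}. We include a proof of the form that we need.

\begin{prop}\label{prop:R}
The complex $R\Gamma(K(\tg/\ft))$ is concentrated in degree $0$, where it is a Cohen--Macaulay $S$-module $R$ of dimension $\dim\fg+r$. Moreover, $H^0R\Gamma(K(\tg))=R$.
\end{prop}

\begin{proof}
Fix $p$, and let $j$ be maximal with $H^j(\tg,\Omega^p_{\tg/\ft})\ne0$. Scaling $X$ makes this group a nonnegatively graded $\bC[\ft]$-module. Since $\tg$ is flat over $\ft$ and $j$ is maximal, its quotient by the augmentation ideal of $\bC[\ft]$ is $H^j(\tN,\Omega^p)$. This quotient is nonzero by the graded Nakayama lemma, so $j\le p$ by \eqref{eq:Broer}. Thus $R\Gamma(K(\tg/\ft))$ has no cohomology in positive degrees.

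Apply Lemma \ref{lem:CM} with $Z=\tg\times\fg$ and $\cW=T_{\tg/\ft}$. Here $K'\cong K$ and $d=\dim\fg+r$. The zero locus is
\[
\widetilde\fC=\{(\fb,X,Y)\mid X,Y\in\fb,\ [X,Y]=0\},
\]
and its image is $\fC$, which has dimension $d$. This proves the first assertion.

Filter $K(\tg)$ by the number of factors pulled back from $\ft$. The quotients are the complexes $\bigwedge^i\ft^*\otimes K(\tg/\ft)[i]$, and the $i$-th one has hypercohomology only in degree $-i$. This proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comm}]
The map $\pi:\tg\to\fg$ is equivariant, so pullback of forms commutes with contraction. It defines a map
\[
\pi^*:R\Gamma(K(\fg))\to R\Gamma(K(\tg)).
\]
By \eqref{eq:duality}, both complexes are self-dual under $R\Hom_S(-,S)[\dim\fg]$. The pairings are given by the wedge product of forms. The transpose of $\pi^*$ is therefore a map in the opposite direction. Taking $H^0$, we obtain $S$-linear maps
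\[
\bC[\fC]\xrightarrow{\ \pi^*\ }R\xrightarrow{\ \tr\ }\bC[\fC].
\]

Where $X$ is regular semisimple, $\pi$ is \'etale. There $K(\tg)$ and its pairing are pulled back from $\fg$, and the transpose of $\pi^*$ is the sum over the $|W|$ sheets. So the composite is multiplication by an element of $\bC[\fC]$ that equals $|W|$ on a dense open set. Such an element differs from $|W|$ by a nilpotent, and so it is a unit.

Hence $\bC[\fC]$ is a direct summand of $R$, and it is Cohen--Macaulay by Proposition \ref{prop:R}. Since $\fC$ is smooth in codimension $1$, it is reduced and normal by Serre's criterion.
\end{proof}

We need one more property of the trace. The augmentation of $K(\tg/\ft)$ assigns to each $f\in R$ a regular function $\bar f$ on $\widetilde\fC$.

\begin{lemma}\label{lem:trace}
Let $(X,Y)\in\fC$ with $X$ regular nilpotent, and let $\fb$ be the unique Borel subalgebra containing $X$. Then $(\tr f)(X,Y)=|W|\,\bar f(\fb,X,Y)$ for all $f\in R$.
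\end{lemma}

\begin{proof}
Choose points $(X_i,Y_i)\in\fC$ converging to $(X,Y)$, with $X_i$ regular semisimple. Then $(\tr f)(X_i,Y_i)$ is the sum of $\bar f(\fb',X_i,Y_i)$ over the $|W|$ Borel subalgebras $\fb'$ containing $X_i$. The flag variety is compact, and every limit of such subalgebras contains $X$. So they all converge to $\fb$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

The case $k=1$ of Theorem \ref{thm:main} is trivial. Let $k\ge2$, and form the Koszul complexes using $\fg=\mathfrak{sl}_k$.

\begin{prop}\label{prop:N}
The complex $R\Gamma(K(\tN,D))$ is concentrated in degree $0$, where it is a Cohen--Macaulay module $N$. The map $S\to N$ given by the section $1$ induces an isomorphism $\bC[\cC_k]\cong N$.
\end{prop}

\begin{proof}
We first locate the zero locus. Suppose that the vector field of $Y$ vanishes at $(X,F_\bullet)$ as a section of $T(-\log D)$. Then $Y$ commutes with $X$ and preserves $F_\bullet$. Let $y_i$ be its eigenvalue on $F_i/F_{i-1}$. If the point is not on $D_i$, then $X$ induces an isomorphism $F_{i+1}/F_i\to F_i/F_{i-1}$ commuting with $Y$, so $y_i=y_{i+1}$. If the point is on $D_i$, let $z$ be a local equation of $D_i$. The contraction of $dz/z$ with the vector field is the eigenvalue of $Y$ on the normal line, namely $\pm(y_i-y_{i+1})$. So again $y_i=y_{i+1}$. Since $Y$ has trace zero, it is nilpotent. Thus the zero locus maps into $\cC_k$.

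Apply Lemma \ref{lem:CM} with $Z=\tN\times\fg$ and $\cW=T(-\log D)$. We have $d=k^2-1=\dim\cC_k$ and $K'=K\otimes\cO(-D)$. The two vanishing hypotheses follow from the two assertions of Theorem \ref{thm:log}. This proves the first claim.

Let $\cC^\circ\subset\cC_k$ be the dense open set where $X$ is regular. It is the bundle of centralizers over the regular nilpotent orbit $\tN\setminus D$. On this orbit $\fg$ surjects onto the tangent bundle, so the Koszul complex resolves $\cO_{\cC^\circ}$ there. Since $N$ is Cohen--Macaulay and $\cC_k$ is irreducible, the only associated prime of $N$ is the generic point of $\cC_k$. So restriction is an injection
\[
\rho:N\hookrightarrow\Gamma(\cC^\circ,\cO),
\]
and $\rho(1)=1$. It remains to show that every function in the image of $\rho$ is the restriction of a polynomial.

Restriction from $\tg$ to $\tN$, followed by the inclusion of forms into logarithmic forms, gives maps
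\[
R\longrightarrow H^0R\Gamma(K(\tN))\longrightarrow N.
\]
The first is surjective, because $R\Gamma(K(\tN))=R\otimes^L_{\bC[\ft]}\bC$ by Proposition \ref{prop:R}. By \eqref{eq:weight} and Proposition \ref{prop:strata}(1), we have $H^j(\tN,\Omega^p(\log D)/\Omega^p)=0$ for $j\ge p$. So $K(\tN,D)/K(\tN)$ has hypercohomology only in negative degrees, and the second map is also surjective.

The composite of these two maps with $\rho$ sends $f\in R$ to the restriction of $\bar f$ to $\cC^\circ$. By Lemma \ref{lem:trace}, this is the restriction of the polynomial function $\tr(f)/k!$. Hence the image of $\rho$ is $\bC[\cC_k]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:N}, the ring $\bC[\cC_k]$ is Cohen--Macaulay. We grade $K(\tN,D)$ by scaling $X$ and $Y$, and give $\Omega^p(\log D)$ an extra factor $t^p$ so that the differential is homogeneous. The isomorphism in Proposition \ref{prop:N} is then bigraded and $GL(V)$-equivariant. So the character of $\bC[\cC_k]$ is the equivariant Euler characteristic of $K(\tN,D)$.

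Push this complex forward to the flag variety. In each bidegree we get a finite complex of homogeneous vector bundles, whose Euler characteristic is obtained by applying $\sigma$ to the alternating sum of their weights. In this convention, the dual $\fn^*$ of the nilradical has weights $x_i/x_j$ for $i<j$. The functions of $X\in\fn$ and $Y\in\mathfrak{sl}_k$ contribute
\[
\frac{1}{\prod_{i<j}(1-q\,x_i/x_j)}\cdot\frac{1}{(1-t)^{k-1}\prod_{i\ne j}(1-t\,x_i/x_j)}.
\]
The bundle $\Omega^1(\log D)$ has a filtration with three quotients. They are the cotangent bundle of the flag variety, a trivial bundle spanned by the logarithmic differentials of the $k-1$ superdiagonal entries of $X$, and $[\fn,\fn]^*$. So its exterior algebra contributes
\[
\prod_{i<j}(1-t\,x_j/x_i)\cdot(1-t)^{k-1}\cdot\prod_{i+1<j}(1-qt\,x_i/x_j).
\]
Multiplying the two expressions and applying $\sigma$ gives $\cD_k$.
\end{proof}

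\begin{proof}[Proof of Corollary \ref{cor:Quot}]
Consider the open subset of $\cC_k\times V^r$ on which the $r$ vectors generate $V$ under $X$ and $Y$. It is Cohen--Macaulay by Theorem \ref{thm:main}, and it is a principal $GL(V)$-bundle over the reduced punctual Quot scheme.
\end{proof}

\section{Skewing formulas for the Delta Conjecture}\label{sec:Delta}

Throughout this section put $m=n-k$.

\begin{proof}[Proof of Theorem \ref{thm:Delta}]
By Theorems \ref{thm:main} and \ref{thm:BHMPS}, the coefficient of $s_\lambda$ in $\omega\Delta'_{e_{k-1}}e_n$ is the bigraded multiplicity of $V_\lambda$ in $\det V\otimes\Sym^mV\otimes\bC[\cC_k]$. The second statement follows by Schur--Weyl duality.

For the first, let $\mu=(m^{k-1},0)$. Then $V_\mu^*\cong\Sym^mV\otimes(\det V)^{-m}$. So the same multiplicity is the bigraded dimension of
\[
\Hom_{GL(V)}\big(V_\lambda\otimes V_\mu,\ (\det V)^{m+1}\otimes\bC[\cC_k]\big).
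\]
The representation $V_\lambda\otimes V_\mu$ is polynomial, so this equals $\langle s_\lambda s_\mu,H_{((m+1)^k)}(x;q,t)\rangle$.
\end{proof}

\begin{example}
For $k=2$, two commuting nilpotent matrices are multiples of a single nilpotent matrix. Hence $\bC[\cC_2]=\bigoplus_{d\ge0}\Sym^d(\bC^2)\otimes V_{(d,-d)}$, and
\[
\omega\Delta'_{e_1}e_n=h_{n-2}^\perp\sum_{d=0}^{n-1}(q^d+q^{d-1}t+\cdots+t^d)\,s_{(n-1+d,\,n-1-d)}.
\]
This is \cite[Proposition 7.5]{GG}.
\end{example}

The character formula also lets us extract low powers of $t$. For instance, the following is \cite[Conjecture 7.3]{GG}.

\begin{corollary}
For $2\le k\le n$, the coefficient of $t$ in $\omega\Delta'_{e_{k-1}}e_n$ is
\[
(1+q+\cdots+q^{k-2})\,s_{(m^{k-1})}^\perp H_{(m+2,(m+1)^{k-2},m)}(x;q).
\]
\end{corollary}

\begin{proof}
Set $L(f)=\sigma\big(f/\prod_{i<j}(1-qx_i/x_j)\big)$, so that $H_\nu(x;q)=\pol\,L(x^\nu)$ for a partition $\nu$. We use the Hall--Littlewood straightening rule \cite[III.2, Example 2]{Macdonald}: if $\nu_{i+1}=\nu_i+1$, then $L(x^\nu)=q\,L(x^{s_i\nu})$. It gives $L(x_i/x_j)=q^{k-1-(j-i)}L(x_1/x_k)$ for $i<j$. So the coefficient of $t$ in $\cD_k$ is
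\[
\sum_{i<j}L(x_i/x_j)-q\sum_{i+1<j}L(x_i/x_j)=\Bigg(\sum_{c=0}^{k-2}(c+1)q^c-\sum_{c=0}^{k-2}c\,q^c\Bigg)L(x_1/x_k).
\]
Multiply by $(x_1\cdots x_k)^{m+1}$, apply $\pol$, and use Theorem \ref{thm:Delta}.
\end{proof}

\section{Next directions}\label{sec:next}

Theorem \ref{thm:Delta} gives each Schur coefficient as the Hilbert series of a space of covariants. It does not give a tableau statistic, as the charge formula of \cite{GG} does at $t=0$.

\begin{q}
Is there a basis of the highest weight vectors in $\bC[\cC_k]$, indexed by tableaux, whose bidegrees extend the charge statistic? By Theorem \ref{thm:Delta}, one such basis would give the Schur expansion of $\Delta'_{e_{k-1}}e_n$ for all $n$.
\end{q}

Gillespie and Griffin prove their skewing formula for all $\Delta$-Springer modules. The corresponding two-parameter objects should be the twists of $K(\tN,D)$ by dominant line bundles.

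\begin{q}
For which line bundles $\mathcal L$ is $R\Gamma(K(\tN,D)\otimes\mathcal L)$ concentrated in degree $0$?
\end{q}

The complex $K(\tN,D)$ is defined in every Lie type, but our proof of Theorem \ref{thm:log} uses type A in Lemma \ref{lem:orbits} and in the fact that $\cO(-D)$ is globally generated. In other types the nilpotent commuting variety can be reducible.

\begin{q}
In other Lie types, is the component containing the pairs with $X$ regular nilpotent Cohen--Macaulay? What is its bigraded character?
\end{q}

\begin{thebibliography}{99}

\bibitem{Theta} H. Bai, F. Gu, Z. Lin, D. Qiu and M. Zhang, \emph{A proof of the Theta conjecture}, arXiv:2611.12451.

\bibitem{Baranovsky} V. Baranovsky, \emph{The variety of pairs of commuting nilpotent matrices is irreducible}, Transform. Groups 6 (2001).

\bibitem{BHMPS} J. Blasiak, M. Haiman, J. Morse, A. Pun and G. H. Seelinger, \emph{A proof of the Extended Delta Conjecture}, Forum Math. Pi 11 (2023), e6.

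\bibitem{BM} W. Borho and R. MacPherson, \emph{Partial resolutions of nilpotent varieties}, Ast\'erisque 101--102 (1983).

\bibitem{Broer} A. Broer, \emph{A vanishing theorem for Dolbeault cohomology of homogeneous vector bundles}, J. Reine Angew. Math. 493 (1997).

\bibitem{Charbonnel} J.-Y. Charbonnel, \emph{Projective dimension and commuting variety of a reductive Lie algebra}, preprint (2020).

\bibitem{DM} M. D'Adderio and A. Mellit, \emph{A proof of the compositional Delta conjecture}, Adv. Math. 402 (2022).

\bibitem{GanGinzburg} W. L. Gan and V. Ginzburg, \emph{Almost-commuting variety, $\mathcal D$-modules, and Cherednik algebras}, Int. Math. Res. Pap. (2006).

\bibitem{GGG1} M. Gillespie, E. Gorsky and S. T. Griffin, \emph{A combinatorial skewing formula for the Rise Delta Theorem}, Comb. Theory 5 (2025).

\bibitem{GGG2} M. Gillespie, E. Gorsky and S. T. Griffin, \emph{A geometric interpretation of the Delta Conjecture}, preprint (2025).

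\bibitem{GG} M. Gillespie and S. T. Griffin, \emph{Cocharge and skewing formulas for $\Delta$-Springer modules and the Delta Conjecture}, arXiv preprint (July 2023).

\bibitem{Ginzburg} V. Ginzburg, \emph{Isospectral commuting variety, the Harish-Chandra $\mathcal D$-module, and principal nilpotent pairs}, Duke Math. J. 161 (2012).

\bibitem{GN} E. Gorsky and A. Negu\c{t}, \emph{Refined knot invariants and Hilbert schemes}, J. Math. Pures Appl. 104 (2015).

\bibitem{HRW} J. Haglund, J. B. Remmel and A. T. Wilson, \emph{The Delta Conjecture}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem{Haiman} M. Haiman, \emph{$t,q$-Catalan numbers and the Hilbert scheme}, Discrete Math. 193 (1998).

\bibitem{Hesselink} W. H. Hesselink, \emph{Characters of the nullcone}, Math. Ann. 252 (1980).

\bibitem{Hreinsdottir} F. Hreinsd\'ottir, \emph{A case where choosing a product order makes the calculation of a Groebner basis much faster}, J. Symbolic Comput. 18 (1994).

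\bibitem{Kaledin} D. Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. 600 (2006).

\bibitem{Kostant} B. Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. 85 (1963).

\bibitem{LePotier} J. Le Potier, \emph{Annulation de la cohomologie \`a valeurs dans un fibr\'e vectoriel holomorphe positif de rang quelconque}, Math. Ann. 218 (1975).

\bibitem{LNY} P. Li, D. Nadler and Z. Yun, \emph{Functions on the commuting stack via Langlands duality}, Ann. of Math. 200 (2024).

\bibitem{Ma} X. Ma, \emph{Rational Cherednik algebras and torus knot invariants}, preprint (2024).

\bibitem{Macdonald} I. G. Macdonald, \emph{Symmetric Functions and Hall Polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem{Ngo} N. V. Ngo, \emph{Commuting varieties of $r$-tuples over Lie algebras}, J. Pure Appl. Algebra 218 (2014).

\bibitem{PS} C. Peters and J. Steenbrink, \emph{Mixed Hodge Structures}, Springer, 2008.

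\bibitem{Popov} V. L. Popov, \emph{Irregular and singular loci of commuting varieties}, Transform. Groups 13 (2008).

\bibitem{Richardson} R. W. Richardson, \emph{Commuting varieties of semisimple Lie algebras and algebraic groups}, Compositio Math. 38 (1979).

\bibitem{Saito1} M. Saito, \emph{Modules de Hodge polarisables}, Publ. RIMS 24 (1988).

\bibitem{Saito2} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).

\end{thebibliography}

\end{document}
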